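\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fv}{\mathfrak v}
\newcommand{\N}{\mathrm N}
\newcommand{\Ad}{\operatorname{Ad}}
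\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\head}[1]{\medskip\noindent\textit{#1.}\ }

\title{Periods of abelian varieties parametrized by Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Zhang \cite{Zh} proved the rank and finiteness parts of the conjecture of Birch and Swinnerton-Dyer for abelian varieties of analytic rank at most one that are parametrized by Shimura curves. In this paper we prove the remaining part, the formula for the leading coefficient, up to a rational factor.

\head{Main results}
Let $F$ be a totally real field of degree $d$ and discriminant $d_F$, and let $\Sigma$ be its set of real places. Let $f$ be a Hilbert newform over $F$ of parallel weight $2$, level $N$ and trivial central character. Write $\pi_w$ for its local components and $E\subset\R$ for its coefficient field. We assume throughout:
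\begin{equation*}
\text{$d$ is odd, or $\pi_w$ is in the discrete series for some finite place $w$.}\tag{JL}
\end{equation*}
This includes the hypothesis of \cite{Zh}. There is then an abelian variety $A/F$ of dimension $n=[E:\Q]$, with $E\subset\operatorname{End}(A)\otimes\Q$, such that $L(s,A)=\prod_{\sigma:E\to\R}L(s,f^\sigma)$. Let $\operatorname{Reg}(A)$ be its regulator. For a nonzero invariant $n$-form $\omega_A$ over $F$, put
\[
\Omega(A)=d_F^{-n/2}\prod_{\tau\in\Sigma}\int_{A(F_\tau)}|\omega_A| .
\]

\begin{mainthm}
Suppose that $r=\operatorname{ord}_{s=1}L(s,f)$ is $0$ or $1$. Then:
\begin{enumerate}
\item $A(F)$ has rank $nr$;
\item $\Sha(A)$ is finite;
\item $L^{(nr)}(1,A)\in\Q^\times\cdot\Omega(A)\operatorname{Reg}(A)$.
\end{enumerate}
In particular the analytic order of $\Sha(A)$ is a rational number, and the $p$-part of the Birch and Swinnerton-Dyer formula holds for all but finitely many primes $p$.
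\end{mainthm}

Parts 1 and 2 are Theorem A of \cite{Zh}, extended to (JL) by \cite{YZZ} and \cite{Ne}. Part 3 is the new statement. For $F=\Q$ it follows from the theory of modular symbols and from \cite{GZ}. For $F\ne\Q$ the known formulas express $L$-values through periods of the Hilbert modular variety, and no correspondence between that variety and $A$ is known in general.

We do not determine the rational number in part 3, so the exact formula remains open. (For elliptic curves over $\Q$ it has been announced in \cite{OA}.) Nor do we remove (JL), without which the existence of $A$ is unknown.

\head{Periods}
Choose a generator $\omega$ of $H^0(A,\Omega^1)$ over $F\otimes E$, with components $\omega_{\tau,\sigma}$. For each $\tau$ choose an $E$-basis $\gamma_\tau^\pm$ of each eigenspace of complex conjugation on $H_1(A_\tau(\C),\Q)$. Put
\[
\Omega_\tau^\pm(f^\sigma)=\Bigl|\int_{\gamma_\tau^\pm}\omega_{\tau,\sigma}\Bigr|,\qquad
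\Omega^\epsilon=\prod_\tau\Omega_\tau^{\epsilon_\tau}\quad\text{for }\epsilon\in\{\pm1\}^\Sigma .
\]
Let $m(\epsilon)$ be the number of $\tau$ with $\epsilon_\tau=-1$. A Hecke character $\chi$ of $F$ of finite order has a sign $\epsilon(\chi)=(\chi_\tau(-1))_\tau$ and a Gauss sum $G(\chi)$, normalized as in \cite{Sh1}.

\begin{mainthm}
For every such $\chi$, of sign $\epsilon$, the number
\[
c(f,\chi)=\frac{L(1,f\otimes\chi)}{i^{m(\epsilon)}\,G(\chi)\,d_F^{1/2}\,\Omega^\epsilon(f)}
\]
lies in $E(\chi)$. For $\sigma\in\Aut(\C)$ we have $\sigma(c(f,\chi))=\pm c(f^\sigma,\chi^\sigma)$, with the sign $+$ if $\sigma$ fixes $E$.
\end{mainthm}

If $A$ is an elliptic curve, this is Deligne's conjecture \cite{De} for $A$ and all its abelian twists. In general it is that conjecture up to a sign at each embedding of $E$.

\begin{mainthm}
Let $\Lambda(f)$ be the value at $1$ of the adjoint $L$-function of $f$, without archimedean factors. Then
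\[
\Lambda(f)\in E^\times\cdot\pi^d\prod_\tau\Omega_\tau^+(f)\,\Omega_\tau^-(f).
\]
\end{mainthm}

Such relations were conjectured by Oda \cite{Od} and Shimura \cite{Sh2}, and refined by Yoshida \cite{Yo}. They are assumed as the ``period conjecture'' in \cite{Di}; see also \cite{GM}. The closest earlier result is due to Harris \cite{Ha}. He factored $\Lambda(f)$ up to $\overline\Q^\times$ when some $\pi_w$ is in the discrete series, and this gives the algebraicity of the above quotients in that case. As far as we know, rationality had been proved only for $F=\Q$, for forms with complex multiplication \cite{Bl1}, and in cases that reduce to these.

\head{Plan of proof}
Forms on a Shimura curve enter the formulas for $L$-values quadratically. To prove rationality we must therefore follow all quantities \emph{modulo squares}.

Let $Z(f)$ be, roughly, $\Lambda(f)$ divided by the Petersson norms of a rational form on the $d$ conjugates of the Shimura curve. In Section 3 we apply Waldspurger's formula along a cycle of odd length of quadratic twists. This shows that $c(f,\chi)^2$ is a constant times $Z(f)$, modulo squares.

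In Section 5 we prove that $Z(f)/Z(f')$ is a square, up to sign, for a second form $f'$. The triple product $L$-function of $f$ with two theta series is a product of two Rankin--Selberg $L$-functions. Each of the three central values is given by the square of a rational period on a quaternionic Shimura variety. The periods of the theta series are not known precisely enough, but they cancel between $f$ and $f'$. The nonvanishing needed here is proved in Section 4. In Section 6 we compare $f$ with an elliptic curve with complex multiplication, where Blasius's theorem applies.

The use of triple products to obtain period relations goes back to Harris and Kudla \cite{HK}. The same factorization underlies the seesaw identity of Ichino and Prasanna \cite{IP}.

\head{Notation}
\begin{itemize}
\item From now on $d\ge2$. Global $L$-functions have no archimedean factors, and those involving $f$ once have center $s=1$. Local factors of $\pi_w$ have center $s=1/2$. Every $\pi_w$ is tempered \cite{Bl2}.
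\item $\N$ is the absolute norm, and $\chi_K$ is the character of a quadratic extension $K/F$.
\item Let $x,y$ be nonzero quantities attached to all conjugates of $f$. We write $x\sim y$ if there is $e\in E^\times$ such that $x(f^\sigma)=\pm\sigma(e)y(f^\sigma)$ for each $\sigma$. We write $x\approx y$ if $e$ can be taken to be a square.
\item A quantity is \emph{equivariant} if applying $\sigma\in\Aut(\C)$ to it gives the same quantity for the conjugated data.
\end{itemize}

\section{Shimura varieties}

This section recalls how quaternionic Shimura varieties behave under $\Aut(\C)$. We then normalize rational forms on them and define $Z(f)$.

\subsection{Conjugation}
If $d$ is even, fix a finite place $w_0$ at which $\pi_{w_0}$ is in the discrete series. Fix also a quadratic field extension $K_0/F_{w_0}$ such that the Jacquet--Langlands transfer of $\pi_{w_0}$ has a nonzero vector fixed by $K_0^\times$. Such a $K_0$ exists \cite{W2,Tu,Sa}.

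Call a proper subset $J\subset\Sigma$ \emph{admissible} if $d-|J|$ is even or $|J|=1$. Let $B_J$ be the quaternion algebra ramified at $\Sigma\setminus J$, and also at $w_0$ if $d-|J|$ is odd. Identify $B_J\otimes\widehat F$ with a fixed algebra $\B_J$ that depends only on the parity of $d-|J|$, and equals $M_2(\widehat F)$ in the even case. Put
\[
X_J=\varprojlim_U\,B_J^\times\backslash(\C\setminus\R)^J\times\B_J^\times/\widehat F^\times U .
\]
This is a tower of projective varieties of dimension $|J|$.

\begin{prop}\label{conj}
Let $\sigma\in\Aut(\C)$.
\begin{enumerate}
\item There is a unique isomorphism $\sigma X_J\simeq X_{\sigma J}$ that commutes with $\B_J^\times$. If $\sigma J=J$, it is the one given by the canonical model.
\item It lifts to the towers for $B_J^\times$ and $B_{\sigma J}^\times$. The lift carries automorphic vector bundles to those of the conjugate weights, compatibly with $\B_J^\times$, with tensor products and with homogeneous differential operators.
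\item Complex conjugation on $X_{\{\tau\}}$ is $[z,b]\mapsto[\bar z,b]$.
\end{enumerate}
\end{prop}

\begin{proof}
Existence in part 1, and part 2, are the conjugation theorems of \cite[II.4, II.5, III.5]{Mi}. They are elementary if $J=\emptyset$.

An automorphism of $X_J$ that commutes with $\B_J^\times$ sends $[z,1]$ to $[hz,b]$ for some $h$ and $b$. Here $b$ normalizes a Zariski dense subgroup of $B_J^\times/F^\times$. So $b$ is rational modulo the center, and we may take $b=1$. Then $h$ centralizes that subgroup, so $h=1$. This proves uniqueness. Part 3 follows, because the two maps are antiholomorphic and commute with $\B_J^\times$.
\end{proof}

\subsection{Local models}\label{models}
Let $\cW_w$ be the Whittaker model of $\pi_w$ for an additive character of conductor $\cO_w$. Write $a(y)=\operatorname{diag}(y,1)$, and give $\cO_w^\times$ volume $1$. The invariant form
\[
b_w(W,W')=\frac{\zeta_w(2)}{\zeta_w(1)L(1,\Ad\pi_w)}\int W(a(y))\,W'(a(-y))\,d^\times y
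\]
equals $1$ on the normalized spherical vector.

For a suitable unit $u_\sigma$, the rule $(\sigma W)(g)=\sigma(W(a(u_\sigma)g))$ maps the model for $f$ to the model for $f^\sigma$. This defines an $E$-structure on $\cW_w$. Local zeta integrals are Laurent series in $\N w^{-s}$, and $\sigma$ acts on their coefficients. It follows that $b_w$ is equivariant. Likewise the functional
\begin{equation}\label{zeta}
l_w(W)=L(\tfrac12,\pi_w\otimes\mu)^{-1}\int W(a(y))\,\mu(y)\,d^\times y
\end{equation}
is equivariant up to a factor $\mu^\sigma(u_\sigma)^{\pm1}$, which does not depend on $f$.

The towers $X_{\{\tau\}}$ are the base changes of one tower $X$ over $F$. The space $\operatorname{Hom}^0(X,A)$ of parametrizations, normalized by the Hodge class, is an $E$-model of the finite part of the Jacquet--Langlands transfer of $f$ \cite[Ch.~3]{YZZ}. If $d$ is even, we take its factor at $w_0$ as local model on the division algebra, with any nonzero invariant form $b_{w_0}$ defined over $E$.

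For each admissible $J$ we have now a representation $\cW_J$ of $\B_J^\times$, with a form $b=\prod b_w$, both defined over $E$.

\subsection{Rational forms}
View holomorphic forms of top degree on $X_J$ as automorphic forms of weight $2$ on $B_J^\times$. Their $f$-isotypic part is isomorphic to $\cW_J$. By Proposition \ref{conj} and Hilbert's Theorem 90, we can choose isomorphisms $\iota_{f,J}$ from $\cW_J$ onto it such that
\[
\sigma\circ\iota_{f,J}=\iota_{f^\sigma,\sigma J}\circ\sigma\qquad(\sigma\in\Aut(\C)).
\]
For $J=\{\tau\}$ we identify the $E$-structure of $\cW_J$ with $\operatorname{Hom}^0(X,A)$, and take $\iota_{f^\sigma,J}(x)=x^*\omega_{\tau,\sigma}$.

Define $Q(f,J)\in\C^\times$ by
\[
\int\iota_{f,J}(x)(g)\;\iota_{f,J}(x')(g\,a(-1)_J)\,dg=Q(f,J)\,b(x,x').
\]
Here $dg$ is the Tamagawa measure of the adjoint group, and $a(-1)_J$ has component $a(-1)$ at the places of $J$. Put
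\[
Z(f)=\frac{\Lambda(f)}{\prod_\tau Q(f,\{\tau\})}\quad(d\text{ odd}),\qquad
Z(f)=\frac{\Lambda(f)}{Q(f,\emptyset)\prod_\tau Q(f,\{\tau\})}\quad(d\text{ even}).
\]

\begin{lem}\label{curve}
We have $Q(f,\{\tau\})\sim\pi^{-1}\Omega_\tau^+\Omega_\tau^-$. If $d$ is even, then $Q(f,\emptyset)\sim1$.
\end{lem}

\begin{proof}
For $J=\emptyset$ the integral is a finite sum with rational weights.

For $J=\{\tau\}$, let $c$ be complex conjugation. The hyperbolic area of the curve lies in $\pi\Q$, so the integral is a rational multiple of $(\pi i)^{-1}\int x^*\omega\wedge c^*x'^*\omega$. Pull the cup product back to $H^1(A_\tau(\C),\Q)$ by $x$ and $x'$. The Hecke operators, and hence the elements of $E$, are self-adjoint for the resulting pairing. The two eigenspaces of $c$ are isotropic, since $c$ reverses orientation. Expanding $\omega$ in the basis dual to $\gamma_\tau^\pm$ gives the assertion.
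\end{proof}

\section{Period formulas}

Here we put the formulas of Waldspurger and Ichino in a form that shows their local factors modulo squares.

\subsection{Toric periods}\label{toric}
Let $K\subset B_J$ be a quadratic extension of $F$, of relative discriminant $d_{K/F}$. Put $T=K^\times/F^\times$, and let $\eta$ be a unitary character of $T(F)\backslash T(\A)$. We use the product of the following measures. At a finite place the image of $\cO_{K,w}^\times$ has volume $1$. At a real place the measure has total volume $1$ if $T$ is compact, and is $dy/|y|$ otherwise.

For $x\in\cW_J$, let $\varphi$ be the form with finite component $\iota_{f,J}(x)$ and a fixed archimedean component. Put $P(x)=\int\varphi(t)\eta(t)\,dt$. Let $j\in B_J^\times$ induce conjugation on $K$. Waldspurger's formula \cite{W1}, \cite[Thm.~1.4]{YZZ}, applied to $\varphi$ and $j\varphi$, states that
\begin{equation}\label{wald}
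P(x)^2=C\,(\N d_{K/F})^{1/2}\,\frac{Q(f,J)\,L(1,f\times\eta)}{\Lambda(f)}\prod_{w<\infty}\alpha_w(x_w),
\end{equation}
where
\[
\alpha_w(x)=\frac{L(1,\chi_{K,w})L(1,\Ad\pi_w)}{\zeta_w(2)L(\frac12,\pi_w\times\eta_w)}\int_{T_w}b_w(tx,jx)\,\eta(t)\,dt .
\]
The constant $C$ depends only on $F$ and on the archimedean data. The local integrals are all nonzero as forms exactly when $B_J$ is the algebra prescribed by the root numbers of Tunnell and Saito \cite{Tu,Sa}. We need three evaluations.

\smallskip
(a) Let $w$ be split. Conjugate $T_w$ to the diagonal torus and put $\mu(y)=\eta(a(y))$. The integral is a product of two zeta integrals. By the local functional equation,
\[
\alpha_w(x)=\kappa_w\,\varepsilon(\tfrac12,\pi_w\otimes\mu)\,l_w(x)^2 ,
\]
where $\kappa_w$ is a value of $\mu$ that does not depend on $f$.

\smallskip
(b) Let $w$ be nonsplit and $\eta_w=1$. Let $x_w^0$ be an $E$-rational generator of the $T_w$-fixed line, and put $l_w(x)=b_w(x,x^0_w)$. Since $j$ acts on that line by a sign,
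\[
\alpha_w(x)=\pm n_w\,l_w(x)^2
\]
with $n_w\in E^\times$ equivariant.

\smallskip
(c) Let $\pi_w$ and $\eta_w$ be unramified, with $\eta_w^2=1$. Let $x$ be the translate of the normalized spherical vector that belongs to a maximal order containing $\cO_{K,w}$. Then $\alpha_w(x)=\pm1$.

If $K_w$ is unramified, this is the standard unramified computation. If $K_w$ is ramified, let $\varpi$ be a uniformizer of $K_w$, put $q=\N w$, and let $t$ be $\eta(\varpi)$ times the Hecke eigenvalue of $f$ at $w$. The integral is $\pm(q+1+t)/(q+1)$, and the factor before it is $(q+1)/(q+1+t)$.

\subsection{Trilinear periods}
Suppose that $\B_J=M_2(\widehat F)$. Let $g,h$ be unitary tempered cuspidal representations of $\mathrm{GL}_2(\A_F)$ with central character $\chi_K$, which transfer to $B_J^\times$. Suppose that at every finite place $h_w$ is induced from a pair of characters $(\mu_w,\mu'_w)$.

Realize $g_w|\det|^{1/2}$ in the Whittaker model for the inverse additive character, and $h_w|\det|^{-1/2}$ in the induced model. Put
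\[
\Psi_w(W,W',\phi)=\frac{L(1,\mu_w/\mu_w')}{L(\frac12,\pi_w\times g_w\otimes\mu_w)}\int W\,W'\,\phi ,
\]
where the integral is over $\mathrm{PGL}_2(F_w)$ modulo the upper unipotent subgroup. As with \eqref{zeta}, this form is equivariant up to a factor that does not depend on $f$.

Fix archimedean vectors on which the archimedean trilinear form is nonzero. By uniqueness of trilinear forms, the integral of $\iota_{f,J}(x)$ against forms in the transfers of $g|\det|^{1/2}$ and $h|\det|^{-1/2}$ equals $I(f)\prod_w\Psi_w$, for a scalar $I(f)$.

\begin{lem}\label{triple}
There is a constant $C\ne0$, independent of $f$, such that
\[
I(f)^2=C\,\frac{Q(f,J)\,L(1,f\times g\times h)}{\Lambda(f)}\prod_{w<\infty}\varepsilon(\tfrac12,\pi_w\times g_w\otimes\mu_w).
\]
\end{lem}

\begin{proof}
Identify the contragredients of $g$ and $h$ with their twists by $\chi_K$. Ichino's formula \cite[Thm.~1.1]{Ic} then expresses the square of the period as $CQ(f,J)L(1,f\times g\times h)/\Lambda(f)$ times a product of local terms. Up to factors independent of $f$, the term at $w$ is
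\[
\frac{L(1,\Ad\pi_w)}{L(\frac12,\pi_w\times g_w\times h_w)}
\]
times the integral of a product of three matrix coefficients.

The numerator cancels against the normalization of $b_w$. By \cite[Lemma 3.4.2]{MV}, the remaining integral is a constant times the product of the Rankin--Selberg integrals of $(W,W',\phi)$ and of the contragredient triple. Under our identification the latter is the integral of $(W,W',M\phi)$, where $M$ is an intertwining operator to the representation induced from $(\mu_w',\mu_w)$. By the local functional equation \cite[\S14]{Ja}, it equals the former times $\gamma(\frac12,\pi_w\times g_w\otimes\mu_w)$, up to a factor independent of $f$. Finally
\[
L(\tfrac12,\pi_w\times g_w\times h_w)=L(\tfrac12,\pi_w\times g_w\otimes\mu_w)\,L(\tfrac12,\pi_w\times g_w\otimes\mu'_w).
\]
So the term at $w$ is a constant times $\varepsilon(\frac12,\pi_w\times g_w\otimes\mu_w)\Psi_w^2$.
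\end{proof}

\section{Geodesic cycles}

In this section we relate $c(f,\chi)^2$ to $Z(f)$. We first compute the product of two quadratic twists, and then combine an odd number of such products.

\subsection{Two twists}
For a character $\chi$ with $\chi^2=1$ and conductor $\mathfrak f_\chi$, put
\[
\cL(\chi)=(\N\mathfrak f_\chi)^{1/2}L(1,f\otimes\chi).
\]
Call $\chi$ \emph{good} if it is trivial at the places dividing $N$ and $\cL(\chi)\ne0$. If $d$ is even, call $\chi$ \emph{special} if the same holds, except that $\chi_{w_0}$ is the character of $K_0$.

Among characters with these local components, the root number of $f\otimes\chi$ changes sign when one real component is changed, or when the component at $w_0$ is changed. Friedberg and Hoffstein \cite[Thm.~B]{FH} proved the following. If finitely many local components are prescribed, compatibly with root number $+1$, then infinitely many quadratic $\chi$ with these components have $\cL(\chi)\ne0$. So good characters exist for every sign $\epsilon$ such that $\prod\epsilon_\tau$ is the root number of $f$. For even $d$, special characters exist for all other signs. Their conductors can be taken prime to any given ideal that is prime to $N$.

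\begin{lem}\label{two}
Let $\chi,\chi'$ be good or special, with coprime conductors. Suppose that their signs agree exactly on an admissible set $J$ with $|J|\le1$. Then
\[
\cL(\chi)\cL(\chi')\approx C_{|J|}\,n_0^{|J|}\,\frac{\Lambda(f)}{Q(f,J)}\prod_{\tau\in J}\bigl(\Omega_\tau^{\chi_\tau(-1)}\bigr)^2 .
\]
Here $C_k\in\pi^{-d-k}\Q^\times$ depends only on $F$ and $k$. The factor $n_0$ is $1$ if $d$ is odd, and $n_{w_0}$ if $d$ is even.
\end{lem}

\begin{proof}
The field $K$ cut out by $\chi\chi'$ embeds in $B_J$, and $d_{K/F}=\mathfrak f_\chi\mathfrak f_{\chi'}$. Take $\eta=\chi\circ\N_{K/F}=\chi'\circ\N_{K/F}$, so that
\[
L(1,f\times\eta)=L(1,f\otimes\chi)L(1,f\otimes\chi').
\]
The character $\eta$ is unramified at all finite places and trivial at those dividing $N$. By (a), (b) and (c) of \S\ref{toric}, there is an $E$-rational $x$ with $\prod\alpha_w(x_w)\approx n_0^{|J|}$.

If $J=\{\tau\}$, conjugate $T_\tau$ to the diagonal torus and take the holomorphic vector of weight $2$. Its matrix coefficient on $a(y)$ is $4y/(1+y)^2$ for $y>0$, and $0$ for $y<0$. So the archimedean integral is $\pm4$, whatever $\eta_\tau$ is. In the normalization of \cite{YZZ}, the constant $C$ in \eqref{wald} is then a rational multiple of $\zeta_F(2)d_F^{1/2}\pi^{|J|-d}$. By the theorem of Siegel and Klingen it lies in $\pi^{d+|J|}\Q^\times$. Up to sign it depends only on $F$ and $|J|$.

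If $J=\emptyset$, then $P(x)\sim1$. If $J=\{\tau\}$, then $iP(x)$ is the integral of $x^*\omega$ over a rational combination of closed geodesics. This is the image of $T(F)\backslash T(\A)$, oriented by $dy/y$ and weighted by $\eta$. By Proposition \ref{conj}, complex conjugation acts on it through $y\mapsto-y$, hence by $\chi_\tau(-1)$. Therefore $P(x)^2\approx(\Omega_\tau^{\chi_\tau(-1)})^2$. Now apply \eqref{wald}.
\end{proof}

\subsection{An odd cycle of twists}

\begin{prop}\label{cycle}
There is a constant $C_F\ne0$, depending only on $F$, such that for every good $\chi$,
\[
\bigl(\cL(\chi)/\Omega^{\epsilon(\chi)}\bigr)^2\approx C_F\,Z(f).
\]
\end{prop}

\begin{proof}
Write $\Sigma=\{\tau_1,\dots,\tau_d\}$ and $\epsilon=\epsilon(\chi)$. Let $m$ be the odd one of $d$ and $d+1$.

Choose good or special characters $\chi_0=\chi,\chi_1,\dots,\chi_{m-1}$ with pairwise coprime conductors, and put $\chi_m=\chi$. We require that, for $1\le k\le d$, the signs of $\chi_{k-1}$ and $\chi_k$ agree only at $\tau_k$. In these $d$ steps each sign changes $d-1$ times. So the requirement is consistent if $d$ is odd. If $d$ is even, then $\chi_d$ and $\chi_m$ have opposite signs everywhere.

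Since $m$ is odd,
\[
\cL(\chi)^2=\prod_{k=1}^m\bigl(\cL(\chi_{k-1})\cL(\chi_k)\bigr)^{(-1)^{k-1}} .
\]
Apply Lemma \ref{two} to each factor. The factors $n_0$ cancel, and $\Lambda(f)$ remains with exponent $1$.

For $\tau=\tau_k$, the sign of $\chi_k$ at $\tau$ is $(-1)^{k-1}\epsilon_\tau$. So an odd $k\le d$ contributes $(\Omega_\tau^{\epsilon_\tau})^2/Q(f,\{\tau\})$. By Lemma \ref{curve}, an even $k$ contributes
\[
Q(f,\{\tau\})/(\Omega_\tau^{-\epsilon_\tau})^2\approx\pi^{-2}(\Omega_\tau^{\epsilon_\tau})^2/Q(f,\{\tau\}).
\]
If $d$ is even, $k=d+1$ contributes $1/Q(f,\emptyset)$.
\end{proof}

\section{Nonvanishing of $L$-series}

Section 5 requires twists by characters of odd prime power order, of $L$-functions with mixed infinity type. We obtain their nonvanishing from a first moment. The trivial bound for its error term just fails, and a sieve saves a power of the logarithm. This device is used in \cite{Te} and \cite{Kh}. The sieve argument is that of Erd\H os and Shiu \cite{Shiu}.

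\subsection{Statement}
Let $K/F$ be a totally imaginary quadratic extension, of class number $h_K$, such that the base change of $f$ to $K$ is cuspidal. Let $\eta$ be a unitary Hecke character of $K$ that is trivial on $\A_F^\times$ and unramified at all finite places.

Let $\ell$ be an odd prime that splits completely in $K$ and is prime to $Nh_K$. Fix a prime $v=\fv\bar\fv$ of $F$ above $\ell$. For an ideal $\fa$ prime to $v$, write $\fa^{h_K}=(x)$ and put
\[
\gamma(\fa)=\ell^{-1}\log(x/\bar x)\in\cO_{K,\fv}=\Z_\ell .
\]
For $k\ge2$, let $Y_k$ be the set of characters $\nu(\fa)=\zeta^{\gamma(\fa)}$, where $\zeta$ runs through the roots of unity of order $\ell^{k-1}$. These have conductor $v^k$. They are trivial on $\A_F^\times$ and at all nonsplit places.

\begin{prop}\label{nonv}
If $L(s,f\times\eta)$ has root number $+1$, then the average of $L(1,f\times\eta\nu)$ over $\nu\in Y_k$ tends to a nonzero limit as $k\to\infty$.
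\end{prop}

Write $L(s+\frac12,f\times\eta)=\sum\lambda(\fa)\N\fa^{-s}$, where $\fa$ runs through the ideals of $K$. Then $|\lambda(\mathfrak p^j)|\le j+1$.

\subsection{A sieve bound}

\begin{lem}\label{sieve}
Fix $0<\theta<1$. Let $\mathcal A$ be a finite family of nonzero ideals of norm at most $X$. Let $D\le X$ be a positive integer, and let $M>0$. Suppose that
\[
\#\{\fa\in\mathcal A:\fd\mid\fa\}=\rho(\fd)M+O(MX^{-4\theta})\qquad(\N\fd\le X^\theta),
\]
where $\rho$ is multiplicative on ideals of coprime norms and $0\le\rho(\fd)\le D/\N\fd$. If $\N\fd$ is prime to $D$, suppose that $\rho(\fd)\le1/\N\fd$, with equality when $\N\fd$ is a prime number. Then
\[
\sum_{\fa\in\mathcal A}|\lambda(\fa)|\ll DM(\log X)^{-1/20}.
\]
\end{lem}

\begin{proof}
As in \cite{EMS}, use the inequality $t\le1+\frac12(t^2-1)-\frac1{18}(t^2-1)^2$ for $0\le t\le2$. The adjoint $L$-function of the base change is finite and nonzero at $1$, and its Rankin--Selberg square has a pole there. Hence
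\begin{equation}\label{ems}
\sum_{\N\mathfrak p\le X}|\lambda(\mathfrak p)|/\N\mathfrak p\le\tfrac{17}{18}\log\log X+O(1).
\end{equation}

Put $z=X^{\theta/(4d+1)}$. Let $\N\fb\le z$ and $2\le y\le z$. For a prime number $p\nmid D\N\fb$, the condition $p\mid\N\fa$ has density $r(p)/p+O(p^{-2})$, where $r(p)$ counts the ideals of norm $p$. Selberg's sieve, with moduli up to $z^2$, gives
\begin{equation}\label{selb}
\#\{\fa=\fb\fc\in\mathcal A:\ \N\fc\text{ has no prime factor}\le y\}\ll\frac{DM(\log\log X)^{2d}}{\N\fb\,\log y}.
\end{equation}

Put $\beta=2^{(4d+1)/\theta}$, $H=1+\log\beta$, $p_0=e^{8H}$, $\kappa=1/(2p_0)$ and $\kappa'=\kappa/(4d)$. Suppose first that for some $p\le z^{\kappa'}$ the $p$-part of $\fa$ has norm greater than $z^\kappa$. Then $\fa$ is divisible by an ideal whose norm is a power of $p$ in $(z^\kappa,z]$. These $\fa$ contribute $O(DMX^{\varepsilon}z^{\kappa'-\kappa})$, and we discard them.

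Order the $p$-parts of each remaining $\fa$ by increasing $p$. Write $\fa=\fb\fc$, where $\fb$ is the longest initial product of norm at most $z$. Let $p$ be the least prime factor of $\N\fc$. If $\fc=1$ or $p>z^{\kappa'}$, then $\lambda(\fc)\ll1$, and \eqref{ems} and \eqref{selb} give the bound.

Otherwise $\N\fb>z^{1/2}$ and $p>p_0$. Define $r$ by $z^{1/(r+1)}<p\le z^{1/r}$. Then $|\lambda(\fc)|\le\beta^{r+1}$. Rankin's trick, with exponent $2Hr/\log z\le\frac14$, bounds the sum of $|\lambda(\fb)|/\N\fb$ over the possible $\fb$ by $O(e^{-Hr}(\log X)^{17/18})$. Apply \eqref{selb} with $y=z^{1/(r+1)}$. The sum over $r$ converges, because $\beta e^{-H}<1$.
\end{proof}

\subsection{Proof of Proposition \ref{nonv}}
Put $q=\ell^k$. The twists by $\nu\in Y_k$ have root number $+1$ and conductor a constant times $q^4$. The approximate functional equation reads
\[
L(1,f\times\eta\nu)=2\sum_{(\fa,v)=1}\lambda(\fa)\nu(\fa)\,\N\fa^{-1/2}\,V(\N\fa/q^2),
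\]
where $V$ is independent of $k$, decreases rapidly, and has $V(0)=1$.

\head{The main term}
Ideals with $\fa=\bar\fa$ have $\nu(\fa)=1$. Their Dirichlet series is
\[
L(2s,\Ad f)\,L(2s,\chi_K)/\zeta_F(4s),
\]
up to finitely many Euler factors that are holomorphic and nonzero for $\operatorname{Re}s>0$. By a shift of contour, their contribution tends to twice the value of this series at $s=\frac12$. That value is not zero.

\head{The error term}
The average of $\nu(\fa)$ vanishes unless $\ell^{k-2}\mid\gamma(\fa)$. After replacing $k$ by $k-1$, it suffices to prove the following. Let $S(X)$ be the sum of $|\lambda(\fa)|$ over the ideals $\fa\ne\bar\fa$ prime to $v$ with $\N\fa\le X$ and $\ell^{k-1}\mid\gamma(\fa)$. Then for $X\le q^3$,
\begin{equation}\label{SX}
X^{-1/2}S(X)\ll q^{-\delta'}+\bigl((X/q^2)^{1/2}+(X/q^2)^{3/2}\bigr)(\log q)^{-1/20}
\end{equation}
for some $\delta'>0$. Indeed, we can sum this against $V$ over dyadic $X$, and the range $X>q^3$ is negligible.

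Fix integral representatives $\fj$ of the ideal classes, prime to $v$. Write $\fj^{h_K}=(y)$, and put $e=h_K(\ell-1)$ and $\delta=1/(2e)$. Each $\fa$ in $S(X)$ equals $x\fj^{-1}$ with $x$ in a lattice
\[
\Gamma=\{x\in\fj:\ x\equiv u\bar x\bmod\fv^k\}.
\]
Here $u$ is one of the at most $\ell-1$ solutions modulo $q$ of $u^e=(y/\bar y)^{\ell-1}$. The lattice $\Gamma$ is an $\cO_F$-module of index $q$ in $\fj$.

After multiplication by a unit of $F$, the element $x$ lies in a ball of radius $R\asymp X^{1/2d}$ in $K\otimes\R$. We shall apply Lemma \ref{sieve}, with $\theta$ small, to the prime-to-$v$ parts of the ideals $x\fj^{-1}$. Below, $\fd$ is prime to $v$.

\head{Case 1: every nonzero $x\in\Gamma$ has $\N x\ge q^\delta$}
As $\Gamma$ is an $\cO_F$-module, its first $d$ successive minima are $\asymp m_1$ and the others are $\asymp m_2$. Here $m_1\gg q^{\delta/2d}$ and $(m_1m_2)^d\asymp q$. So the ball contains $O(X^{1/2}q^{-\delta/2}+X/q)$ nonzero points of $\Gamma$. With $\lambda(\fa)\ll X^\varepsilon$, this gives \eqref{SX} for $X\le q^{2-\delta/2}$.

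For larger $X$ we have $R/m_2\gg q^{\delta/4d}$. Counting the points of $\Gamma\cap\fd\fj$ in the ball verifies the hypothesis of Lemma \ref{sieve}, with $\rho(\fd)=1/\N\fd$, $D=\ell$ and $M\asymp X/q$. This gives \eqref{SX}.

\head{Case 2: some nonzero $x_1\in\Gamma$ has $\N x_1<q^\delta$}
The integer $x_1^e\bar y^{\ell-1}-\bar x_1^ey^{\ell-1}$ lies in $\fv^k$ and has norm $O(q^{1/2})$. For large $k$ it therefore vanishes. So $u_1=x_1/\bar x_1$ is one of the finitely many solutions in $K$ of $u_1^e=(y/\bar y)^{\ell-1}$. We have $u_1\equiv u$ modulo $\fv$, hence modulo $\fv^k$ by Hensel's lemma.

Thus $\Gamma$ contains $\Gamma_1=\fj\cap Fx_1$, and we may take $x_1$ from a fixed finite set. The points of $\Gamma_1$ give ideals with $\fa=\bar\fa$, which do not occur in $S(X)$.

The other cosets of $\Gamma_1$ in $\Gamma$ are distinguished by the nonzero value of $t=x\bar x_1-\bar xx_1$. This is a purely imaginary element of $v^k\cO_K$ of size $O(R)$. So $O(X^{1/2}/q)$ cosets meet the ball, and none do unless $X\gg q^2$.

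In one such coset, consider the points in a ball of radius $2R$. There are $M\asymp X^{1/2}$ of them. The density $\rho(\fd)$ of those in $\fd\fj$ is $0$ or $[\Gamma_1:\Gamma_1\cap\fd\fj]^{-1}$. It is $0$ unless $\fd+\bar\fd$ divides $t$. Moreover
\[
[\Gamma_1:\Gamma_1\cap\fd\fj]\gg[\cO_F:\fd\cap\cO_F]\ge\N\fd\big/\N(\fd+\bar\fd)^{1/2}.
\]
The first inequality is an equality if $\N\fd$ is prime to a fixed integer $D_0$. Hence, with $D_0$ large and divisible by $\ell$, Lemma \ref{sieve} applies with $D=D_0\N t/q^2\ll X/q^2$. Summing over the cosets gives \eqref{SX}.\qed

\section{CM points and triple products}

We now compare $Z(f)$ with $Z(f')$. Here $f'$ is a second newform as in the introduction, of level $N'$, with rational coefficients. If $d$ is even, we assume that the same pair $(w_0,K_0)$ serves for $f$ and $f'$. We first prove one relation among three Shimura varieties, and then iterate it along a tree of subsets of $\Sigma$.

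\subsection{Auxiliary characters}\label{aux}
For $\tau\in\Sigma$, and for a nonempty $S\subset\Sigma$ of even size, put
\[
R(f,\{\tau\})=Q(f,\{\tau\}),\qquad R(f,S)=\Lambda(f)/Q(f,\Sigma\setminus S).
\]
In both cases write $R(S)=R(f,S)/R(f',S)$.

A \emph{splitting} is an unordered pair $\{S_1,S_2\}$ of disjoint nonempty subsets of $\Sigma$, of one of two kinds.
\begin{itemize}
\item First kind: both have one element. We put $J_k=S_k$ for $k=1,2$.
\item Second kind: both have even size. We put $J_k=\Sigma\setminus S_k$ for $k=1,2$.
\end{itemize}
In either case put $J_3=\Sigma\setminus(S_1\cup S_2)$. The three sets are admissible, $\B_{J_1}=\B_{J_2}$, and $\B_{J_3}=M_2(\widehat F)$.

For each kind choose a totally imaginary quadratic extension $K/F$ over which $f$ and $f'$ stay cuspidal. We take it split at all places dividing $NN'$, with one exception: for the first kind and even $d$ we take $K_{w_0}=K_0$. Fix an embedding $\widehat K\to\B_{J_1}$ that is diagonal at split places and integral at almost all places.

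Choose a CM type $\{\tilde\tau\}$ of $K$, and let $w_K$ be the number of roots of unity in $K$. For $J\subset\Sigma$ put
\[
\xi_J(\fa)=\prod_{\tau\in J}\tilde\tau(x/\bar x)^{w_K},\qquad\fa^{h_K}=(x).
\]
This is an unramified Hecke character, trivial on $\A_F^\times$ and at the nonsplit finite places. Its component at $\tau$ is $(\bar z/z)^{a}$, with $a=h_Kw_K$, if $\tau\in J$. It is trivial at the other real places.

Choose $\ell$ as in Section 4, prime to $N'$ and unramified in $E$. For $\nu$ as in Section 4 put
\[
\eta_k=(\xi_{J_k}\nu)^2\qquad(k=1,2).
\]
For both $f$ and $f'$, the algebra prescribed by Tunnell and Saito for $\eta_k$ is $B_{J_k}$. In particular the root numbers are $+1$.

\subsection{CM periods}
Take the toric period $P$ for $(J_k,\eta_k)$, with the archimedean vector that transforms under $T$ by $\eta_k^{-1}$. By uniqueness of toric functionals,
\[
P=p_k(f)\prod_wl_w
\]
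for a scalar $p_k(f)$. At nonsplit places we use the same vectors $x_w^0$ for all $J_k$, spherical for almost all $w$. By \eqref{wald}, $p_k(f)\ne0$ if and only if $L(1,f\times\eta_k)\ne0$.

\begin{lem}\label{cm}
The vanishing of $p_k(f)$ is preserved by $\Aut(\C)$. If $p_k(f')\ne0$, then $p_k(f)/p_k(f')$ is equivariant.
\end{lem}

\begin{proof}
Write $J=J_k$. The points of $X_J$ fixed by $K^\times\subset\B_J^\times$ form $2^{|J|}$ orbits under $\widehat K^\times$. The orbits are distinguished by the characters of $K^\times$ on the tangent space.

At such a point, the completed stalk of the canonical bundle is a product of eigenlines for $K^\times$. They are spanned by the monomials in the disc coordinates, and their characters are distinct. On exactly one orbit there is an eigenline whose character is the restriction of the finite part of $\eta_k^{-1}$. Choose a point in that orbit, and let $\mathrm{pr}$ be the projection to this line.

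Taylor coefficients in the disc coordinates are, up to constants, the values of the Maass--Shimura derivatives. So $P$ is a constant multiple of the finite average
\[
\varphi\longmapsto\int_{K^\times\widehat F^\times\backslash\widehat K^\times}\mathrm{pr}(t\varphi)\,\eta_k(t)\,dt ,
\]
and the constant is the same for $f$ and $f'$. The description of this average uses only the algebraic structure of $X_J$ and the action of $\B_J^\times$. The lemma follows from Proposition \ref{conj} and \S\ref{models}.
\end{proof}

The characters $\nu$ of a given conductor are all conjugate over the field generated by $E$ and the conjugates of $K$, because $\ell$ is unramified in that field. Proposition \ref{nonv} and Lemma \ref{cm} therefore give
\begin{equation}\label{nz}
L(1,f\times\eta_k)\,L(1,f'\times\eta_k)\ne0
\end{equation}
for all but finitely many $\nu$. For each of the two fields $K$, fix one $\nu$ such that \eqref{nz} holds for all splittings of its kind.

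\subsection{The basic relation}
Let $g$ and $h$ be the automorphic inductions to $F$ of $\xi_{J_1}/\xi_{J_2}$ and $\xi_{J_1}\xi_{J_2}\nu^2$. They are cuspidal, and they do not change when $J_1$ and $J_2$ are interchanged. We have
\begin{equation}\label{fact}
L(s,f\times g\times h)=L(s,f\times\eta_1)\,L(s,f\times\eta_2).
\end{equation}
Outside $J_3$ both have weight $2a+1$, so they transfer to $B_{J_3}^\times$. At the places of $J_3$ their weights are $(1,1)$ for the first kind, and $(1,4a+1)$ for the second.

Every finite component $h_w$ is a principal series. At a split place let $\mu_w$ be the component of $\xi_{J_1}\xi_{J_2}\nu^2$ on $a(y)$. At a nonsplit place let $\mu_w=1$. Lemma \ref{triple} now applies with $J=J_3$. Put
\[
t(f)=I(f)/Q(f,J_3)\quad\text{(first kind)},\qquad t(f)=I(f)\quad\text{(second kind)}.
\]
These numbers are nonzero, by \eqref{nz} and \eqref{fact}.

\begin{lem}\label{tri}
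The ratio $t(f)/t(f')$ is equivariant, and is symmetric in $J_1$ and $J_2$.
\end{lem}

\begin{proof}
The ratio does not depend on the archimedean vectors, or on the identifications of the transfers of $g$ and $h$ with their local models. All other data are symmetric in $J_1$ and $J_2$.

All weights of $g$ and $h$ are odd. So the holomorphic forms in their twists by $|\det|^{\pm1/2}$ are sections of automorphic vector bundles. Conjugation by $\sigma$ carries them to the forms attached to the conjugate characters.

For the first kind, multiply such sections for $g|\det|^{1/2}$ and $h|\det|^{-1/2}$, contracting the coefficients at the definite places. The result is a form of top degree on $X_{J_3}$. Write its $f$-isotypic component as $\iota_{f,J_3}(x')$. Its trilinear period against $\iota_{f,J_3}(x)$, translated by $a(-1)_{J_3}$, is $Q(f,J_3)b(x',x)$. So $b(x',x)=t(f)\prod\Psi_w$.

For the second kind, take the Rankin--Cohen bracket of $\iota_{f,J_3}(x)$ with a section for $g|\det|^{1/2}$, of order $2a-1$ at each place of $J_3$. It has the weight of $h|\det|^{1/2}$. Project it to that isotypic component, and pair it with a vector in the contragredient of the finite part. The result is $t(f)\prod\Psi_w$, up to a constant independent of $f$.

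In each case the archimedean trilinear form is nonzero on the vectors used. Indeed, the product or the bracket is the lowest weight vector in the unique copy of the largest of the three representations inside the tensor product of the other two.

Products, brackets and isotypic projections commute with $\sigma$, up to constants independent of $f$, by Proposition \ref{conj}. So do the forms $\Psi_w$. The constants cancel in the ratio.
\end{proof}

\begin{prop}\label{basic}
For each splitting there is a number $y\ne0$ such that
\[
\frac{R(S_1\cup S_2)}{R(S_1)R(S_2)}=\pm y^2 .
\]
It is an equivariant function of $f$, the CM type, $\nu$ and the unordered pair $\{S_1,S_2\}$.
\end{prop}

\begin{proof}
Let $n(f)$ be the product of the $n_w$ over the nonsplit finite places. Let $\varepsilon_k(f)$ be the product of the root numbers in \S\ref{toric}(a) for $\eta_k$. Below, $C$ denotes constants that are the same for $f$ and $f'$. By \eqref{wald},
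\[
p_k(f)^2=\pm C\,n(f)\,\varepsilon_k(f)\,Q(f,J_k)\,L(1,f\times\eta_k)/\Lambda(f).
\]

At a split place, $\varepsilon(\frac12,\pi_w\times g_w\otimes\mu_w)$ is the product of the local factors of $\varepsilon_1(f)$ and $\varepsilon_2(f)$. At a nonsplit place it is $\varepsilon(\frac12,\pi_w)\varepsilon(\frac12,\pi_w\otimes\chi_{K,w})=\pm1$. By Lemma \ref{triple} and \eqref{fact}, the root numbers and the central values cancel in the quotient:
\[
\Bigl(\frac{n(f)\,I(f)}{p_1(f)\,p_2(f)}\Bigr)^2=\pm C\,\frac{\Lambda(f)\,Q(f,J_3)}{Q(f,J_1)\,Q(f,J_2)} .
\]

Let $y_0$ be the value of $nt/(p_1p_2)$ at $f$, divided by its value at $f'$. By Lemmas \ref{cm} and \ref{tri}, $y_0$ is equivariant and symmetric. The last formula gives the assertion, with $y=y_0$ for the first kind and $y=y_0^{-1}$ for the second.
\end{proof}

\subsection{Descent to the coefficient field}

\begin{prop}\label{square}
There is $z\in E(i)^\times$ such that $Z(f^\sigma)/Z(f')=\pm\sigma(z)^2$ for all $\sigma\in\Aut(\C)$.
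\end{prop}

\begin{proof}
Let $\Sigma'$ be $\Sigma$ if $d$ is even, and the complement of one place $\tau_0$ if $d$ is odd. A \emph{tree} is a way of dividing $\Sigma'$ into single places by successive splittings. Multiply the relations of Proposition \ref{basic} over the splittings of a tree. This gives
\begin{equation}\label{tree}
\frac{Z(f)}{Z(f')}=\frac{R(\Sigma')}{\prod_{\tau\in\Sigma'}R(\{\tau\})}=\pm z^2,\qquad z=\prod y .
\end{equation}
The left side does not depend on the tree or on the auxiliary data. Conjugating all of these by $\sigma$, we find $Z(f^\sigma)/Z(f')=\pm\sigma(z)^2$. In particular $z^4\in E$. Also, a change of the tree or of the auxiliary data multiplies $z$ by a power of $i$.

Let $M$ be a finite Galois extension of $\Q$ that contains $E$, $i$, $z$ and the conjugates of $F$. The map $\sigma\mapsto\sigma(z)/z$ is a character of $\Gal(M/E(i))$ of order dividing $4$. It remains to show that it is trivial on every element $\sigma_0$ whose order is a power of $2$. We do so by choosing all the data to be stable under a lift of $\sigma_0$.

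\head{The tree}
The orbits of $\sigma_0$ on $\Sigma$ have sizes that are powers of $2$. If $d$ is odd, take $\tau_0$ to be a fixed point. Group the remaining fixed points in pairs. First split off, one after another, these pairs and the nontrivial orbits. Then split each pair. Split each nontrivial orbit into its two orbits under $\sigma_0^2$, these into orbits under $\sigma_0^4$, and so on. The splittings of this tree are permuted by $\sigma_0$.

\head{The auxiliary data}
Choose two prime numbers $r_1,r_2$ that split completely in $M$ and are prime to $2NN'$. Choose the field $K$ of the $k$-th kind to be ramified at exactly one place above $r_k$, and unramified above the other prime.

An inertia group at $r_k$ acts trivially on $M$ and on the embeddings of the other field. It interchanges the two embeddings of $K$ above exactly one $\tau$, and every $\tau$ occurs in this way. Hence $\sigma_0$ has a lift $\sigma$ that preserves both CM types. Choose $\ell$ to split completely in $M$ and in both fields. After multiplication by an element of inertia at $\ell$, the lift also fixes all roots of unity of $\ell$-power order.

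Now $\sigma$ fixes $f$, the CM types and the characters $\nu$. By Proposition \ref{basic} it permutes the factors $y$ in \eqref{tree}. It therefore fixes their product, and so it fixes $z$.
\end{proof}

\section{Proof of the main theorems}

We first prove Theorem B for good characters. The three theorems then follow from known formulas.

\subsection{Comparison with a CM curve}

\begin{prop}\label{good}
For every good $\chi$ we have $\cL(\chi)\sim d_F^{1/2}\,\Omega^{\epsilon(\chi)}$.
\end{prop}

\begin{proof}
Put $c(f)=\cL(\chi)/(d_F^{1/2}\Omega^{\epsilon(\chi)})$. This is a real number. Let $f'$ be as in Section 5, and define $c(f')$ with any character that is good for $f'$. By Propositions \ref{cycle} and \ref{square}, there is $z\in E(i)$ such that
\[
\bigl(c(f^\sigma)/c(f')\bigr)^2=\pm\sigma(z)^2
\]
for all $\sigma$. Thus $c(f)/c(f')$ lies in $E(i)\cap\R=E$. Since all the $c(f^\sigma)$ are real, we obtain
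\begin{equation}\label{cc}
c(f)\sim c(f').
\end{equation}

Choose a prime $p\equiv3\pmod4$ that splits completely in $F$. Let $A_0$ be the curve $y^2=x^3+px$ over $F$, and let $f_0$ be its newform. The $L$-function of a quadratic twist $A_0^\chi$ is that of an algebraic Hecke character of the CM field $F(i)$, with values in $\Q(i)$. Blasius \cite{Bl1} proved Deligne's conjecture for such characters. So the real number $L(1,A_0^\chi)/\Omega(A_0^\chi)$ lies in $\Q(i)$, hence in $\Q$. As $\Omega(A_0^\chi)$ is a rational multiple of $(d_F\N\mathfrak f_\chi)^{-1/2}\Omega^{\epsilon(\chi)}(f_0)$, we have $c(f_0)\in\Q^\times$.

If $d$ is odd, apply \eqref{cc} with $f'=f_0$.

Suppose that $d$ is even. The form $f_0$ is supercuspidal at any place $w_1$ above $p$. By Hilbert irreducibility and weak approximation, there is an elliptic curve over $F$ that has split multiplicative reduction at $w_0$ and $w_1$, and whose $3$-torsion is absolutely irreducible over $F(\mu_3)$. Such a curve is modular \cite[Thm.~3]{FLS}. Let $f_1$ be its newform. At $w_0$ and $w_1$ its Jacquet--Langlands transfer is the trivial representation, so every $K_0$ serves for $f_1$. Apply \eqref{cc} to $(f,f_1)$ at $w_0$ and to $(f_0,f_1)$ at $w_1$. This gives $c(f)\sim c(f_1)\sim c(f_0)$.
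\end{proof}

\subsection{Proof of Theorem C}
Apply Lemma \ref{two} to two good characters, with $J=\emptyset$ if $d$ is even and $J=\{\tau\}$ if $d$ is odd. By Lemma \ref{curve} and Proposition \ref{good} it becomes
\begin{equation}\label{adj}
\Lambda(f)\sim\pi^d\prod_\tau\Omega_\tau^+\Omega_\tau^- .
\end{equation}
This proves Theorem C.\qed

\subsection{Proof of Theorem B}
We use Shimura's theorem \cite[Thm.~4.3]{Sh1}, whose nonvanishing hypothesis in weight $2$ is supplied by \cite{Ro}. It provides nonzero numbers $u^\epsilon(f^\sigma)$ with two properties. First, $L(1,f\otimes\chi)/(G(\chi)u^{\epsilon}(f))$ is equivariant for all $\chi$ of sign $\epsilon$. Second, $u^\epsilon u^{-\epsilon}\sim C\Lambda(f)$, where $C$ depends only on $F$. So we must show that
\begin{equation}\label{u}
u^\epsilon\sim i^{m(\epsilon)}d_F^{1/2}\,\Omega^\epsilon .
\end{equation}
For quadratic $\chi$ we have $G(\chi)=\pm i^{m(\epsilon)}(\N\mathfrak f_\chi)^{1/2}$. Thus Proposition \ref{good} proves \eqref{u} whenever $\prod\epsilon_\tau$ is the root number of $f$.

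If $d$ is even, every other $\epsilon$ is the sign of a special character $\chi$. Pair $\chi$ with a good character in Lemma \ref{two}, and use \eqref{adj}. This gives $\cL(\chi)\sim d_F^{1/2}\Omega^\epsilon$, as required.

If $d$ is odd, every other $\epsilon$ is the negative of a sign already treated. By \eqref{adj} and the relation for $u^\epsilon u^{-\epsilon}$, formula \eqref{u} holds for these $\epsilon$ up to a constant that depends only on $F$. The form $f_0$ has a supercuspidal component, so by \cite{FH} it has quadratic twists of every sign with nonzero central value. Blasius's theorem therefore gives \eqref{u} for $f_0$ and all $\epsilon$. Hence the constant is rational.\qed

\subsection{Proof of Theorem A}
Only part 3 needs a proof. Let $(e_j)$ be a basis of $E$ over $\Q$. Compute $\Omega(A)$ with the forms $e_j\omega$ and the cycles $e_j\gamma_\tau^+$. The determinant at $\tau$ is $\pm\operatorname{disc}(e_j)\prod_\sigma\Omega_\tau^+(f^\sigma)$. Hence
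\[
\Omega(A)\in\Q^\times\prod_\sigma\Bigl(d_F^{1/2}\prod_\tau\Omega_\tau^+(f^\sigma)\Bigr).
\]
If $r=0$, the trivial character is good. Proposition \ref{good}, multiplied over $\sigma$, gives the assertion.

Let $r=1$, and let $P$ generate $A(F)\otimes\Q$ over $E$. Let $\hat h(P)\in E\otimes\R$ be its $E$-bilinear N\'eron--Tate height, for some polarization. The same determinant computation gives $\operatorname{Reg}(A)\in\Q^\times\prod_\sigma\hat h(P)_\sigma$.

The root number of $f$ is $-1$. So there is a character $\chi_K$ of sign $(-1,\dots,-1)$ that is good if $d$ is odd, and special if $d$ is even. Since $L(1,f\otimes\chi_K)\ne0$, part 1 for the twist shows that $A(K)\otimes\Q=A(F)\otimes\Q$.

The Gross--Zagier formula \cite[Thm.~1.2]{YZZ} applies to $K$ and the curve $X$. It is an identity in $E\otimes\C$ of the same shape as \eqref{wald}, with the height of the Heegner point in place of $P(x)^2$. Its constant lies in $\pi^d\Q^\times$, as in Lemma \ref{two}, and its local factors lie in $E$. Thus
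\[
L'(1,f)\,\cL(\chi_K)\sim\pi^{-d}\Lambda(f)\,\hat h(P).
\]
By Theorem B and \eqref{adj},
\[
L'(1,f)\sim d_F^{1/2}\,\hat h(P)\prod_\tau\Omega_\tau^+ .
\]
The product over $\sigma$ is part 3.\qed

\end{document}
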